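\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}

\title{Superheavy Skeleta and Log Minimal Models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{set}[prop]{Setting}
\newtheorem{ex}[prop]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
When is the skeleton of an ample divisor a rigid subset of the ambient projective manifold? We give a criterion which allows arbitrary singularities and does not require the manifold to be monotone. The criterion is that the pair should be minimal in the sense of Mori theory.

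Let $M$ be a complex projective manifold of dimension $n$, $D$ an effective ample $\R$-divisor, and $\omega$ any K\"ahler form Poincar\'e dual to $D$. The complement of $D$ has a canonical Liouville form, whose skeleton we denote by $L$. Shrinking the complement by the Liouville flow gives compact sets $L_\sigma$ for $\sigma\in[0,1]$, where $L_0=L$ and $L_\sigma$ occupies a fraction $\sigma^n$ of the volume of $M$.

Heaviness and superheaviness are taken with respect to the fundamental class. The ground field is $\Q$, or any field if $M$ is semipositive. By \cite{EP}, a heavy set is stably non-displaceable, and a superheavy set meets every heavy set and cannot be displaced by any symplectomorphism.

\begin{thm}\label{nef}
If, for some $c>0$, the pair $(M,cD)$ is log canonical and $K_M+cD$ is nef, then $L$ is superheavy. In particular, if $K_M$ is nef, then $L$ is superheavy for every $D$.

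More generally, if $(M,cD)$ is log canonical and $K_M+\tau D$ is nef, where $0<c\leq\tau$, then $L_{1-c/\tau}$ is superheavy.
\end{thm}

For non-displaceability alone, much less is needed.

\begin{thm}\label{nonuniruled}
If $M$ is not uniruled, then $L$ is heavy for every $D$.
\end{thm}

For reduced log canonical divisors in low dimensions we also prove the converse of Theorem \ref{nef}.

\begin{thm}\label{converse}
Suppose $n\leq 3$, $D$ is reduced, and $(M,D)$ is log canonical. Then $L$ is superheavy over $\Q$ if and only if $K_M+D$ is nef.

If $K_M+D$ is not nef, let $\tau>1$ be the least number for which $K_M+\tau D$ is nef. Then $L_\sigma$ is superheavy over $\Q$ if and only if $\sigma\geq 1-1/\tau$.
\end{thm}

For $n\geq4$ we obtain this converse only under a hypothesis on quantum homology (Proposition \ref{face}).

Our main result, Theorem \ref{main}, is stronger than Theorem \ref{nef}. Without monotonicity, rational curves in different directions have different sizes, and a singularity should be measured differently in each direction. When $M$ is fibred, the log discrepancy of a valuation can be replaced by a weighted sum of its log discrepancies on the total space and on the bases. This settles the following example, in which the case $a=b$ is Theorem 1.1 of Gathercole \cite{Ga}, and the case $a<b$ is out of reach of Theorem \ref{nef}.

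\begin{thm}\label{Klein}
Let $M=S^2(a)\times S^2(b)$ be a product of round spheres of areas $a$ and $b$, with $a<2b$. Let $(p_i,\theta_i)$ be action-angle coordinates, with $|p_1|\leq a/2$ and $|p_2|\leq b/2$. Then Evans' Lagrangian Klein bottle \cite{Ev}
\begin{equation}
\mathcal K=\{p_1=2p_2,\ 2\theta_1+\theta_2=0\}
\end{equation}
is superheavy if $a\leq b$, and is not heavy if $a>b$.
\end{thm}

\subsection{Key Idea}
The usual way to bound a spectral invariant is to list the periodic orbits of a model Hamiltonian and compare their actions with their indices. The list requires a normal form near $D$, and the comparison requires $c_1$ to be proportional to $[\omega]$. We avoid both by never locating an orbit.

A path of K\"ahler forms, straightened out by Moser's trick, turns ordinary holomorphic discs into solutions of Floer's equation. We use a path which concentrates part of the form along $D$. The resulting Hamiltonians converge to a radial function, whatever the singularities of $D$. By Jensen's formula, their spectral invariants can only be large if there is a sphere whose order of contact with $D$ at one point is large compared with its area.

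Spheres inside $D$ have infinite order of contact, but we are free to perturb the Cauchy--Riemann equation away from the point of contact. After a generic perturbation, the germ of every solution defines a divisorial valuation, whose log discrepancy is bounded by the index. Log canonicity then bounds the order of contact in terms of $c_1$. If the perturbation is small, the class of the sphere is effective, and nefness bounds $c_1$ in terms of the area.

\subsection{Background}
Rigidity of skeleta was discovered by Biran \cite{Bi}, and superheavy sets were introduced by Entov and Polterovich \cite{EP}. Tonkonog and Varolgunes \cite{TV} proved that certain skeleta in Calabi--Yau manifolds are SH-full, and suggested that this should hold well beyond the Calabi--Yau case. Sun \cite{Su} proved superheaviness for smooth divisors in negatively monotone manifolds. Borman, Sheridan and Varolgunes \cite{BSV} found SH-full neighbourhoods of the skeleton for normal crossings divisors in positively monotone manifolds. Jo and Kang \cite{JK} have since made a detailed study of smooth divisors of low degree in that setting. Superheaviness implies SH-fullness by \cite{MSV}, and the converse was recently proved in \cite{AD}.

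The closest work to ours is \cite{Ga}. It keeps the monotonicity assumption of \cite{BSV}, but allows singularities which carry commuting local circle actions, such as quasihomogeneous curve singularities. Its numerical condition compares the weight and the action of each circle action. For a quasihomogeneous singularity, this is the log canonical inequality for the corresponding monomial valuation. The symplectic divisors in these papers need not be algebraic, whereas we use the complex structure throughout.

We borrow three ideas. The interpretation of paths of K\"ahler potentials as Hamiltonian flows in imaginary time is due to Semmes \cite{Se} and Donaldson \cite{Do}. Transversality for jets of holomorphic curves follows Cieliebak and Mohnke \cite{CM}. The passage from arcs to valuations is due to Ein, Lazarsfeld and Musta\c{t}\u{a} \cite{ELM}. A relation between discrepancies and indices of Reeb orbits was found earlier by McLean \cite{McL}.

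\subsection{Outline}
Section \ref{s2} defines the radial function and recalls spectral invariants. In Section \ref{s3} we bound spectral invariants by actions of perturbed holomorphic discs. In Section \ref{s4} we construct our Hamiltonians and estimate these actions. In Section \ref{s5} we attach valuations to perturbed spheres, using a transversality lemma from the Appendix. Section \ref{s6} contains the main theorem, the proofs of Theorems \ref{nef} and \ref{nonuniruled}, and a bound in the opposite direction. Theorems \ref{converse} and \ref{Klein} are proved in Section \ref{s7}.

\section{Skeleta}\label{s2}

\subsection{The Radial Function}
We write $J$ for the complex structure and $d^cf=-df\circ J$. Thus $dd^cf=\Delta f\,dx\wedge dy$ on $\C$, and $\iota_{\nabla f}\omega=d^cf$. The Hamiltonian vector field of $f$ is $X_f=J\nabla f$.

\begin{set}\label{basic}
Let $M$ be a connected projective manifold, $D=\sum\kappa_iD_i$ with $\kappa_i>0$, and $\omega$ a K\"ahler form Poincar\'e dual to $D$. By the Poincar\'e--Lelong formula and the $dd^c$-lemma, there is a function $\psi:M\to[-\infty,0]$ such that $\omega+dd^c\psi$ is the current of integration over $D$. Locally, $\psi$ differs by a smooth function from $\frac1{2\pi}\sum\kappa_i\log|h_i|$, where $h_i$ is an equation for $D_i$.

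On $X=M\setminus D$, the form $\theta=-d^c\psi$ is a primitive for $\omega$, with Liouville vector field $Z=-\nabla\psi$. Let $t_+(x)\in(0,\infty]$ be the time for which the forward flowline of $Z$ through $x$ exists. Define $\rho=e^{-t_+}$ on $X$ and $\rho=1$ on $D$, and let
\begin{equation}
L=\rho^{-1}(0),\qquad L_\sigma=\rho^{-1}[0,\sigma],\qquad \rho_\sigma=\max(\rho-\sigma,0).
\end{equation}
Along each flowline, $\rho$ is smooth and $Z\rho=\rho$.
\end{set}

\begin{lem}\label{continuous}
The function $\rho$ is continuous on $M$.
\end{lem}
\begin{proof}
Pull back $\psi$ to a log resolution of $D$. In suitable coordinates centred at any point over $D$, it is the sum of $\sum_{i\leq k}a_i\log|x_i|$, with $a_i>0$, and a smooth function. Near that point, $|d\psi|$ is therefore at least a constant multiple of $\max_{i\leq k}|x_i|^{-1}$. The resolution is Lipschitz, so by compactness there is $\epsilon>0$ such that $|d\psi|^2\geq e^{-\epsilon\psi}$ near $D$ in $M$.

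Since $Z\psi=-|d\psi|^2$, for large $R$ the flow crosses $\{\psi=-R\}$ transversely, and then leaves $X$ within time $e^{-\epsilon R}/\epsilon$. The time $t_R:M\to[0,\infty]$ needed to enter $\{\psi\leq-R\}$ is thus continuous, and $e^{-t_R}\to\rho$ uniformly as $R\to\infty$.
\end{proof}

In particular $L$ is compact, and is the largest compact subset of $X$ preserved by the flow.

\subsection{Spectral Invariants}
We follow the conventions of \cite{EP}, in which a capped loop $(\gamma,u)$ has action $\int_\gamma H\,dt-\int u^*\omega$. In the quantum product, a sphere of area $e$ is weighted by $T^e$. We write $\val(x)$ for the least exponent of $T$ in a quantum homology class $x$.

For $x\neq0$, the spectral invariant $c(x,H)$ is monotone in $H$, and $c(x,H+C)=c(x,H)+C$ for constants $C$. It is therefore $1$-Lipschitz in $H$ and extends to continuous functions. We have $c(x,0)=-\val(x)$. If $x*y\neq0$, and $H,H'$ are real multiples of the same function, we have the triangle inequality
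\begin{equation}\label{triangle}
c(x*y,H+H')\leq c(x,H)+c(y,H').
\end{equation}
See \cite{FOOO} for these properties on a general closed symplectic manifold.

\begin{defn}[Heavy and Superheavy Sets]
Let $\zeta(H)=\lim_{\ell\to\infty}c([M],\ell H)/\ell$. A compact set $K$ is heavy if $\zeta(H)\geq\min_KH$ for all $H$, and superheavy if $\zeta(H)\leq\max_KH$ for all $H$.
\end{defn}

\begin{lem}\label{criterion}
If $c([M],\ell\rho_\sigma)$ is bounded above for $\ell>0$, then $L_\sigma$ is superheavy. If $c([pt],\ell\rho_\sigma)$ is bounded above for $\ell>0$, then $L_\sigma$ is heavy.
\end{lem}
\begin{proof}
Given $H$ and $\epsilon>0$, for large $C$ we have
\begin{equation}
\min_{L_\sigma}H-\epsilon-C\rho_\sigma\leq H\leq\max_{L_\sigma}H+\epsilon+C\rho_\sigma.
\end{equation}
The first hypothesis gives $\zeta(C\rho_\sigma)\leq0$. The second gives $\zeta(-C\rho_\sigma)\geq0$, because $0\leq c([M],-\ell\rho_\sigma)+c([pt],\ell\rho_\sigma)$ by \eqref{triangle}.
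\end{proof}

\section{Holomorphic Discs}\label{s3}
In this section $\omega$ is any K\"ahler form on $M$, and $Y\subset M$ is a non-empty closed subvariety of pure dimension.

\subsection{Perturbed Curves}
We use the coordinates $w=e^{2\pi(s+it)}$ on $\C^*$, and let $\Sigma_S=\{|w|\leq e^{2\pi S}\}\subset\C$.

\begin{defn}[Perturbed Curve]
A perturbation is a smooth family $\nu=(\nu_{s,t})$ of vector fields on $M$, with $|\nu|<1$, which vanishes unless $-1\leq s\leq0$. A $\nu$-curve is a smooth map $u$ from $\Sigma_S$, $\C$ or $\CP^1$ to $M$ such that
\begin{equation}
\partial_su+J\partial_tu=\nu(u).
\end{equation}
We write $\alpha_u(s)=\int_{\Sigma_s}u^*\omega$.
\end{defn}

A $\nu$-curve satisfies
\begin{equation}\label{energy}
|\partial_su|^2+|\partial_tu|^2=2\omega(\partial_su,\partial_tu)+|\nu(u)|^2,
\end{equation}
so a bound on area gives a bound on energy. Its graph is pseudoholomorphic, so Gromov compactness applies. The bubbles are holomorphic spheres in $M$.

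\begin{defn}[Chain]
A chain from $x$ to $Y$ is a connected finite union $\Gamma$ of rational curves which contains $x$ and meets $Y$. If $x\in Y$, we also allow $\Gamma=\emptyset$. Its total area is denoted by $\omega(\Gamma)$.
\end{defn}

Apart from the formal properties above, we need one fact from Floer theory, which comes from the construction of the PSS map (\cite{PSS}, \cite[Chapter 12]{MS}, and \cite{FOOO} in general).

\begin{lem}\label{PSS}
Let $H_{s,t}$ be Hamiltonians and $J_{s,t}$ compatible almost-complex structures. Suppose they equal $(0,J)$ for $s\leq0$ and are independent of $s$ for $s\gg0$, with non-degenerate limiting Hamiltonian $H_\infty$. For any perturbation $\nu$, there exist a finite energy solution $\tilde u:\C\to M$ of
\begin{equation}\label{Floer}
\partial_s\tilde u+J_{s,t}\big(\partial_t\tilde u-X_{H_{s,t}}(\tilde u)\big)=\nu(\tilde u)
\end{equation}
and a chain $\Gamma$ from $\tilde u(0)$ to $Y$, such that
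\begin{equation}\label{PSSbound}
c([Y],H_\infty)\leq\lim_{s\to\infty}\left(\int_0^1H_{s,t}(\tilde u(s,t))\,dt-\int_{\Sigma_s}\tilde u^*\omega\right)-\omega(\Gamma).
\end{equation}
\end{lem}
\begin{proof}
The image of $[Y]$ under the PSS map is represented by the Floer cycle which counts solutions of \eqref{Floer} with the marked point $0$ constrained to the cycle $Y$. Its class does not depend on $\nu$: scaling $\nu$ to zero gives a chain homotopy, with energy bounded by \eqref{energy}. Some generator of this cycle has action at least $c([Y],H_\infty)$.

The compactified moduli space with this output is non-empty, whether or not the data are regular. In the virtual construction this holds because an empty moduli space counts as zero. In the semipositive construction, approximate the data by regular data and take a limit of such generators and solutions.

A point of the compactification consists of a solution $\tilde u$, a sequence of Floer cylinders, and trees of holomorphic spheres. The marked point is either $0$ or lies on a tree attached at $0$, whose image is the chain $\Gamma$. Each cylinder lowers the action of the output, and each sphere lowers it by its area. This gives \eqref{PSSbound}.
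\end{proof}

\subsection{Paths of Potentials}

\begin{set}\label{path}
Let $\varphi_s$, $s\in\R$, be a smooth path of functions on $M$, zero for $s\leq0$, such that each $\omega_s=\omega+dd^c\varphi_s$ is K\"ahler. Let $f_s$ be the isotopy with $f_0=id$ generated by $V_s=-\nabla^{\omega_s}\dot\varphi_s$. Since $\iota_{V_s}\omega_s=-d^c\dot\varphi_s$, we have $f_s^*\omega_s=\omega$. Let
\begin{equation}
G_s=-\dot\varphi_s\circ f_s .
\end{equation}
For a $\nu$-curve $u$, let
\begin{equation}
P_u(s)=\int_0^1\varphi_s(u(s,t))\,dt,\qquad \A_u(s)=-P_u'(s)-\alpha_u(s).
\end{equation}
\end{set}

\begin{prop}\label{disc}
In Setting \ref{path}, for any perturbation $\nu$ and any $S,\epsilon>0$, there exist a $\nu$-curve $u:\Sigma_S\to M$ and a chain $\Gamma$ from $u(0)$ to $Y$ such that
\begin{equation}
c([Y],G_S)\leq\A_u(S)-\omega(\Gamma)+\epsilon.
\end{equation}
\end{prop}
\begin{proof}
Take $(H_{s,t},J_{s,t})=(G_s,f_s^*J)$ for $s\leq S$. Extend these data so that $H_\infty$ is non-degenerate and $\int_S^\infty\max|\partial_sH_{s,t}|\,ds\leq\epsilon/2$. Let $\tilde u$ and $\Gamma$ be given by Lemma \ref{PSS}. For $s\geq S$, the derivative of the bracket in \eqref{PSSbound} is at most $\max|\partial_sH_{s,t}|$. Also $|H_\infty-G_S|\leq\epsilon/2$. Hence
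\begin{equation}\label{atS}
c([Y],G_S)\leq\int_0^1G_S(\tilde u(S,t))\,dt-\int_{\Sigma_S}\tilde u^*\omega-\omega(\Gamma)+\epsilon.
\end{equation}

Define $u(s,t)=f_s(\tilde u(s,t))$ on $\Sigma_S$. The map $f_s$ carries $-(f_s^*J)X_{G_s}$ to the $\omega_s$-gradient of $-\dot\varphi_s$, which is $V_s$. Since $\partial_su=df_s(\partial_s\tilde u)+V_s$, Equation \eqref{Floer} says exactly that $u$ is a $\nu$-curve.

The discs $\tilde u|_{\Sigma_S}$ and $f_S^{-1}\circ u$ are homotopic relative to the boundary. Along the boundary, $d^c\varphi_S(\partial_tu)=d\varphi_S(\partial_su)$. So by Stokes' theorem,
\begin{equation}\label{Stokes}
\int_{\Sigma_S}\tilde u^*\omega=\int_{\Sigma_S}u^*\omega_S=\alpha_u(S)+\int_0^1d\varphi_S(\partial_su(S,t))\,dt.
\end{equation}
As $G_S(\tilde u)=-\dot\varphi_S(u)$ on the boundary, the first two terms on the right of \eqref{atS} add up to $\A_u(S)$.
\end{proof}

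\begin{cor}\label{static}
For any smooth $H:M\to\R$ and $\epsilon>0$, there exist a holomorphic disc $u:\Sigma_1\to M$ and a chain $\Gamma$ from $u(0)$ to $Y$ such that
\begin{equation}
c([Y],H)\leq\int_0^1H(u(1,t))\,dt-\int_{\Sigma_1}u^*\omega-\omega(\Gamma)+\epsilon.
\end{equation}
\end{cor}
\begin{proof}
Take $\nu=0$, $S=1$ and $\varphi_s=-\delta(s)H$, where $\delta$ is $C^0$-small, vanishes for $s\leq0$, and has $\delta(1)=0$ and $\delta'(1)=1$. Then $f_s$ depends only on $\delta(s)$, so $f_1=id$ and $G_1=H$.
\end{proof}

\section{Construction of Hamiltonians}\label{s4}

\subsection{Concentrating the K\"ahler Form}

\begin{set}\label{model}
In Setting \ref{basic}, fix $\sigma\in(0,1)$ and $\ell>0$, and let $\beta=1-\sigma$. Choose a smooth convex function $\chi$ with $\chi=0$ on $[-\infty,0]$ and $\chi'=1$ on $[1,\infty)$, so that
\begin{equation}\label{chi}
\max(x-1,0)\leq\chi(x)\leq\max(x,0).
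\end{equation}
Let
\begin{equation}
\varphi_s=\beta\chi(\psi+\ell s),\qquad g_s=1-\beta\chi'(\psi+\ell s)\in[\sigma,1].
\end{equation}
These functions are constant near $D$, and hence smooth on $M$.
\end{set}

If $h$ is any affine function of $s$, then on $X\times\C^*$
\begin{equation}\label{positive}
\omega+dd^c\big(\beta\chi(\psi+h)\big)=(1-\beta\chi')\,\omega+\beta\chi''\,d(\psi+h)\wedge d^c(\psi+h)\geq\sigma\omega.
\end{equation}
The inequality extends to $M\times\C^*$ by continuity. In particular each $\omega_s$ is K\"ahler, so we are in Setting \ref{path}.

\begin{lem}\label{Moser}
In Setting \ref{model}, let $H_s=g_s\circ f_s-\sigma$. Then $G_s=\ell H_s-\beta\ell$. We have $H_s\geq\rho_\sigma$ for all $s$, and $H_s\to\rho_\sigma$ uniformly as $s\to\infty$.
\end{lem}
\begin{proof}
The first claim follows from $\dot\varphi_s=\ell(1-g_s)$. For $s$ in a bounded interval, $f_s$ is the identity near $D$. On $X$ we have $\omega_s=d(g_s\theta)$ and $\theta(Z)=0$, so
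\begin{equation}
\iota_Z\omega_s=(g_s+Zg_s)\theta,\qquad\iota_{V_s}\omega_s=-\dot g_s\theta.
\end{equation}
Here $Zg_s=\beta\chi''|d\psi|^2\geq0$, so $V_s=-\dot g_s(g_s+Zg_s)^{-1}Z$. Thus $f_s$ moves points along flowlines of $Z$. Since $Z(g_s\rho)=(g_s+Zg_s)\rho$, the derivative of $(g_s\rho)\circ f_s$ with respect to $s$ vanishes. Therefore
\begin{equation}
(g_s\circ f_s)\cdot(\rho\circ f_s)=\rho.
\end{equation}
This gives $g_s\circ f_s\geq\max(\rho,\sigma)$. If $g_s(f_s(x))>\sigma$, then $\psi(f_s(x))\leq1-\ell s$. By Lemma \ref{continuous}, $\rho(f_s(x))$ is then uniformly close to $1$ for large $s$, and so $g_s(f_s(x))$ is uniformly close to $\rho(x)$.
\end{proof}

\subsection{Action}
For a $\nu$-curve $u$, let $m_u(s)=\int_0^1\psi(u(s,t))\,dt\leq0$.

\begin{lem}\label{action}
In Setting \ref{model}, let $u:\Sigma_S\to M$ be a $\nu$-curve, and let $0<s<S$. Then
\begin{equation}\label{areabound}
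\alpha_u(s)\leq-\A_u(S)+\frac{\beta\ell s}{S-s}.
\end{equation}
If $u(\partial\Sigma_s)$ is disjoint from $D$, then also
\begin{equation}\label{actionbound}
\A_u(S)+\beta\ell\leq-\beta m_u'(s)-\alpha_u(s)+\frac{1-m_u(s)}{S-s}.
\end{equation}
\end{lem}
\begin{proof}
We drop the subscript $u$. The curve is holomorphic over $[0,S]$, so $\alpha$ is non-decreasing there. Pulling back \eqref{positive} by the graph of $u$ and integrating over $t$ gives $P''+\alpha'\geq0$. Thus $\A$ is non-increasing, and
\begin{equation}\label{average}
(S-s)\A(S)\leq\int_s^S\A=P(s)-P(S)-\int_s^S\alpha.
\end{equation}
By \eqref{chi}, $P(s)\leq\beta\ell s$ and $P(S)\geq0$. This proves \eqref{areabound}.

For the second claim, $\psi\circ u$ is not identically $-\infty$, and $\omega+dd^c\psi\geq0$. So the sum of $m$ and a primitive of $\alpha$ is convex on $[0,S]$. Comparing it with its tangent at $s$ gives Jensen's inequality
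\begin{equation}
m(S)\geq m(s)+(S-s)\big(m'(s)+\alpha(s)\big)-\int_s^S\alpha.
\end{equation}
By \eqref{chi}, $P(S)\geq\beta(m(S)+\ell S-1)$. Substituting into \eqref{average}, we get
\begin{equation}
(S-s)\big(\A(S)+\beta\ell+\beta m'(s)+\beta\alpha(s)\big)\leq\beta(1-m(s))-(1-\beta)\int_s^S\alpha.
\end{equation}
Since $\int_s^S\alpha\geq(S-s)\alpha(s)$ and $\beta<1$, this implies \eqref{actionbound}.
\end{proof}

\section{Valuations}\label{s5}

\subsection{Arcs}

\begin{defn}[Log Discrepancy]
By a valuation on a projective manifold $N$ we mean $v=q\ord_E$, where $q\geq0$ is an integer and $E$ is a prime divisor on a smooth birational model $N'\to N$. Its log discrepancy is
\begin{equation}
A_N(v)=q\,(1+\ord_EK_{N'/N}).
\end{equation}
Its centre is the image of $E$ in $N$, or all of $N$ if $q=0$. A pair $(N,\Delta)$ is log canonical if $v(\Delta)\leq A_N(v)$ for all $v$.
\end{defn}

Let $J_mN$ be the variety of $m$-jets of holomorphic maps $(\C,0)\to N$, and $J_\infty N$ the space of formal arcs. An irreducible closed cylinder $C\subset J_\infty N$ is the preimage of an irreducible closed subvariety of some $J_mN$, and $\codim C$ is the codimension of that subvariety. For a rational function $h$, let $v_C(h)$ be the order of $h$ along a general arc of $C$.

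\begin{thm}[{\cite[Theorems 2.1 and 2.7]{ELM}}]\label{cylinders}
If $C$ is an irreducible closed cylinder, then $v_C$ is a valuation in the above sense, and $A_N(v_C)\leq\codim C$.
\end{thm}

More precisely, $v_C$ is trivial if $C$ dominates $N$. Otherwise $v_C=q\ord_E$, and $C$ is contained in a cylinder of codimension $A_N(v_C)$, namely the closure of the set of arcs with contact order $q$ along $E$.

\subsection{Index}

\begin{set}\label{tower}
In Setting \ref{basic}, let
\begin{equation}
M=N_1\to N_2\to\dots\to N_r
\end{equation}
be surjective holomorphic submersions of projective manifolds, where $r=1$ is allowed. Let $\pi_j:M\to N_j$ be the composites and $n_j=\dim N_j$. Write $K_j=\pi_j^*K_{N_j}$. For a valuation $v$ on $M$, let $A_j(v)$ be the log discrepancy of its restriction to the function field of $N_j$.
\end{set}

\begin{defn}[Adapted Perturbation]
A perturbation is adapted if each vector field $\nu_{s,t}$ projects to a vector field on every $N_j$.
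\end{defn}

\begin{prop}\label{index}
In Setting \ref{tower}, there are arbitrarily $C^\infty$-small perturbations $\nu$ with the following property. For every $\nu$-curve $u:\CP^1\to M$, there is a valuation $v$ on $M$ such that
\begin{enumerate}
\item the centre of $v$ contains $u(\infty)$,
\item the order of contact of $u$ with $D_i$ at $\infty$ is $v(D_i)$, and in particular is finite,
\item $A_j(v)\leq n_j-K_j\cdot[u]$ for $j=1,\dots,r$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose a countable algebraically closed field $k_0\subset\C$ over which the $N_j$, the maps between them, and the $D_i$ are defined. The spaces $J_mN_j$ have countably many smooth irreducible locally closed subvarieties defined over $k_0$. By Lemma \ref{transversality}, we can choose a small adapted $\nu$ so that, whenever such a subvariety contains the jet of $\pi_j\circ u$ at $\infty$ for a $\nu$-curve $u$, its codimension is at most $n_j-K_j\cdot[u]$.

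Fix $u$, and let $\gamma_j$ be the arc of $\pi_j\circ u$ at $\infty$, in the coordinate $1/w$. Let $W_{j,m}\subset J_mN_j$ be the smallest closed subvariety defined over $k_0$ which contains the $m$-jet of $\gamma_j$. By minimality it is irreducible, and this jet is a smooth point of it. Hence
\begin{equation}
\codim W_{j,m}\leq n_j-K_j\cdot[u]\quad\text{for all }m.
\end{equation}
The preimage of $W_{j,m}$ in $J_{m+1}N_j$ is irreducible, has the same codimension, and contains $W_{j,m+1}$. As the codimensions are bounded, it equals $W_{j,m+1}$ for all large $m$. So the smallest closed subset $C_j\subset J_\infty N_j$ defined over $k_0$ and containing $\gamma_j$ is an irreducible cylinder, of codimension at most $n_j-K_j\cdot[u]$.

Let $v=v_{C_1}$. Its centre is the closure of the image of $C_1$ in $M$, which gives Property 1. Having contact at least $q$ with $D_i$ is a closed condition defined over $k_0$, so it holds for $\gamma_1$ if and only if it holds on all of $C_1$. This gives Property 2. By minimality again, $C_j$ is the closure of the image of $C_1$. So $v$ restricts to $v_{C_j}$, and Property 3 follows from Theorem \ref{cylinders}.
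\end{proof}

\section{Rigidity of Skeleta}\label{s6}

\subsection{Main Theorem}

\begin{thm}\label{main}
In Setting \ref{tower}, let $F\subset M$ be a closed subvariety which contains every rational curve that meets it, and let $U$ be an open neighbourhood of $F$. Suppose $\lambda_1,\dots,\lambda_r\geq0$ and $\sigma\in[0,1)$ satisfy
\begin{enumerate}
\item $\big(D+\sum_j\lambda_jK_j\big)\cdot C\geq0$ for every rational curve $C\subset F$,
\item $(1-\sigma)\,v(D)\leq\sum_j\lambda_jA_j(v)$ for every valuation $v$ whose centre meets $U$.
\end{enumerate}
Then for every non-empty closed subvariety $Y\subset F$ of pure dimension and every $\ell>0$,
\begin{equation}\label{mainbound}
c([Y],\ell\rho_\sigma)\leq\sum_j\lambda_jn_j.
\end{equation}
In particular, $L_\sigma$ is heavy if $F\neq\emptyset$, and superheavy if $F=M$.
\end{thm}
\begin{proof}
The last sentence follows from \eqref{mainbound} by Lemma \ref{criterion}. The hypotheses persist when $\sigma$ increases, so by continuity we may assume $\sigma>0$. Fix $\ell$, use the path from Setting \ref{model}, and let $c_0=c([Y],\ell\rho_\sigma)$. Note that $c_0\geq c([Y],0)=0$.

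We first choose the perturbation. If $\nu$ is sufficiently $C^\infty$-small, then every $\nu$-curve $u:\CP^1\to M$ which meets $F$ and has area at most $\ell$ satisfies
\begin{equation}\label{near}
u(\CP^1)\subset U,\qquad\Big(D+\sum_j\lambda_jK_j\Big)\cdot[u]\geq0.
\end{equation}
Otherwise, take counterexamples for a sequence of perturbations tending to zero. A subsequence Gromov converges to a connected holomorphic nodal curve of genus zero. Its image meets $F$, and so lies in $F$. Late terms of the subsequence then lie in $U$ and have the same homology class as the limit, which contradicts Hypothesis 1. Fix $\nu$ this small, and as in Proposition \ref{index}.

By Proposition \ref{disc} and Lemma \ref{Moser}, for each $S\in\mathbb N$ there is a $\nu$-curve $u_S:\Sigma_S\to M$ with
\begin{equation}\label{carrier}
0\leq c_0\leq c([Y],G_S)+\beta\ell\leq\A_{u_S}(S)+\beta\ell+\frac1S.
\end{equation}
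There is a chain from $u_S(0)$ to $Y$, so $u_S(0)\in F$. By \eqref{areabound} and \eqref{carrier},
\begin{equation}
\limsup_{S\to\infty}\alpha_{u_S}(s)\leq\beta\ell\quad\text{for every }s>0.
\end{equation}
This bound does not depend on $s$. So a subsequence converges in $C^\infty_{loc}$, away from finitely many bubble points in $\C$, to a $\nu$-curve of area at most $\beta\ell$. By removal of singularities, the limit extends to $u:\CP^1\to M$. The points $u(0)$ and $\lim u_S(0)$ are equal or are joined by a tree of bubbles. Hence $u(0)\in F$, and $u$ satisfies \eqref{near}.

Let $v$ be the valuation of $u$ from Proposition \ref{index}. The contact orders at $\infty$ are finite, so for all large $s$ the circle $\partial\Sigma_s$ avoids both $u^{-1}(D)$ and the bubble points. For such $s$, we can combine \eqref{actionbound} with \eqref{carrier} and let $S\to\infty$, to obtain
\begin{equation}
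c_0\leq-\beta m_u'(s)-\alpha_u(s).
\end{equation}
Near $\infty$, $\psi\circ u$ is the sum of $-v(D)s$ and a smooth function of $1/w$. Letting $s\to\infty$ therefore gives
\begin{equation}
c_0\leq\beta v(D)-D\cdot[u].
\end{equation}
The centre of $v$ contains $u(\infty)\in U$. So by Hypothesis 2, Proposition \ref{index} and \eqref{near},
\begin{equation}
c_0\leq\sum_j\lambda_j\big(n_j-K_j\cdot[u]\big)-D\cdot[u]\leq\sum_j\lambda_jn_j.\qedhere
\end{equation}
\end{proof}

\begin{cor}[Proof of Theorem \ref{nef}]
If $(M,cD)$ is log canonical and $K_M+\tau D$ is nef, where $0<c\leq\tau$, then $L_{1-c/\tau}$ is superheavy. If $K_M$ is nef, then $L$ is superheavy.
\end{cor}
\begin{proof}
Apply Theorem \ref{main} with $F=U=M$, $r=1$ and $\lambda_1=1/\tau$. If $K_M$ is nef, take $\tau=c$ so small that $(M,cD)$ is log canonical.
\end{proof}

\begin{cor}[Proof of Theorem \ref{nonuniruled}]
If $M$ is not uniruled, then $L$ is heavy.
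\end{cor}
\begin{proof}
A very general point $x\in X$ lies on no rational curve. Take $F=\{x\}$, $U=X$, $r=1$ and $\lambda_1=\sigma=0$. A valuation whose centre meets $X$ has $v(D)=0$.
\end{proof}

\subsection{A Lower Bound}
Let $\hbar\in(0,\infty]$ be the least area of a rational curve in $M$. The multiplicity of $D$ at a point $y$ is $\mult_yD=\sum\kappa_i\mult_yD_i$.

\begin{prop}\label{reverse}
In Setting \ref{basic}, let $Y$ be a non-empty closed subvariety of pure dimension, with $\mult_yD\geq\kappa>0$ for all $y\in Y$. If $\sigma\in[0,1)$ and $(1-\sigma)\kappa\leq\hbar$, then
\begin{equation}
c([Y],-\kappa\rho_\sigma)\leq-(1-\sigma)\kappa.
\end{equation}
\end{prop}
\begin{proof}
By continuity we may assume $\sigma>0$. Use Setting \ref{model} with $\ell=1$, fix $R>0$, and let $H=-\kappa(g_R-\sigma)\leq0$. We will show that $c([Y],H)\leq-\beta\kappa$ on the symplectic manifold $(M,\omega_R)$. Pulling back by $f_R$ then gives $c([Y],-\kappa H_R)\leq-\beta\kappa$ on $(M,\omega)$, and the result follows from Lemma \ref{Moser} as $R\to\infty$.

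By Corollary \ref{static}, applied to $\omega_R$, it suffices to prove
\begin{equation}\label{cost}
\int_{\Sigma_1}u^*\omega_R-\int_0^1H(u(1,t))\,dt+\omega(\Gamma)\geq\beta\kappa
\end{equation}
for every holomorphic disc $u$ and chain $\Gamma$ from $u(0)$ to $Y$. All three terms are non-negative, so this holds if $\Gamma\neq\emptyset$.

Otherwise $u(0)\in Y$, so $\psi\circ u\leq\kappa s+O(1)$. The function
\begin{equation}
q(s)=\beta\int_0^1\chi\big(\psi(u(s,t))+R-\kappa(s-1)\big)\,dt
\end{equation}
is therefore bounded on $(-\infty,1]$. By \eqref{positive}, $q'+\alpha_u$ is non-decreasing. Its limit at $-\infty$ is zero, because $q$ is bounded and $\alpha_u\to0$. Using Stokes' theorem as in \eqref{Stokes},
\begin{equation}
0\leq q'(1)+\alpha_u(1)=\int_{\Sigma_1}u^*\omega_R-\kappa\int_0^1\big(1-g_R(u(1,t))\big)\,dt.
\end{equation}
Since $\kappa(1-g_R)=H+\beta\kappa$, this is \eqref{cost}.
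\end{proof}

\begin{cor}\label{lower}
With $Y$ and $\kappa$ as in Proposition \ref{reverse}, suppose $0\leq e<\hbar$ and $\val([Y]^{*k})\leq ek$ for all $k\geq1$. If $L_\sigma$ is superheavy, then $\sigma\geq1-e/\kappa$.
\end{cor}
\begin{proof}
If not, then after increasing $\sigma$ we may assume $e<(1-\sigma)\kappa\leq\hbar$. By \eqref{triangle},
\begin{equation}
-ek\leq c([Y]^{*k},0)\leq k\,c([Y],-\kappa\rho_\sigma)+c([M],k\kappa\rho_\sigma)\leq-k(1-\sigma)\kappa+o(k),
\end{equation}
which is impossible for large $k$.
\end{proof}

\begin{ex}
Let $D\subset\CP^2$ consist of $d\geq3$ lines through a point, each with coefficient $1/d$. The set $L_{1/3}$ is superheavy, as was shown in \cite[Theorem 1.4]{Ga}; this is the case $c=2$, $\tau=3$ of Theorem \ref{nef}. Take $Y$ to be the common point. Then $\kappa=\hbar=1$, and we can take $e=2/3$ because $[pt]^{*3}=T^2[\CP^2]$. So no smaller $L_\sigma$ is superheavy.
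\end{ex}

\section{Examples}\label{s7}

\subsection{Reduced Divisors}
In this subsection the ground field is $\Q$, $D$ is reduced, and $(M,D)$ is log canonical. If $K_M+D$ is nef, then $L$ is superheavy by Theorem \ref{nef}. Suppose it is not, and let $\tau>1$ be least such that $K_M+\tau D$ is nef. Let $*_0$ be the product obtained from $*$ by keeping only the curve classes $B$ with $(K_M+\tau D)\cdot B=0$.

\begin{prop}\label{face}
If $[D]$ is not nilpotent for $*_0$, then $L_\sigma$ is superheavy if and only if $\sigma\geq1-1/\tau$.
\end{prop}
\begin{proof}
Sufficiency is Theorem \ref{nef}. A term $xT^e$ of $[D]^{*k}$ coming from curves of total class $B$ has $e=D\cdot B$, and $x$ has complex codimension $k+K_M\cdot B$. So
\begin{equation}
\codim x+\tau e=k+(K_M+\tau D)\cdot B.
\end{equation}
By nefness, the terms with $\codim x+\tau e=k$ add up to the $k$-th power of $[D]$ for $*_0$. This is non-zero, so $\val([D]^{*k})\leq k/\tau$. Since $D$ is integral, $\hbar\geq1>1/\tau$. Now apply Corollary \ref{lower} with $Y=D$ and $\kappa=1$.
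\end{proof}

\begin{cor}[Proof of Theorem \ref{converse}]
If $n\leq3$, then $L_\sigma$ is superheavy if and only if $\sigma\geq1-1/\tau$.
\end{cor}
\begin{proof}
We check the hypothesis of Proposition \ref{face}. By the rationality and base point free theorems \cite[Chapter 3]{KM}, a multiple of $K_M+\tau D$ defines a morphism with connected fibres. It contracts exactly the curves on which this class vanishes.

Suppose first that a general fibre $F$ has positive dimension. The curves counted by $*_0$ lie in fibres, and $F$ has trivial normal bundle. So restriction to $F$ is a ring homomorphism from $*_0$ to the quantum product of $F$, and it sends $\tau[D]$ to $c_1(F)$. Since $\tau>1$, $F$ is a Fano manifold of index at least $2$ and dimension at most $3$. By the classification \cite{IP}, it is toric, homogeneous, or a threefold of Picard rank one. In these cases quantum multiplication by $c_1(F)$ has a non-zero eigenvalue, by \cite{Gal}, \cite{CL} and \cite{GZ} respectively.

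Suppose instead that the morphism is birational. Every contracted curve has $-K_M\cdot C=\tau D\cdot C>1$. By Mori's classification of extremal rays \cite{Mo}, $n=3$, $\tau=2$, and the morphism blows down disjoint planes with normal bundle $\mathcal O(-1)$. Let $E$ be one of them and $l\subset E$ a line, so $D\cdot l=1$. The lines in $E$ are regular, and there is one through any two points. Counting them gives
\begin{equation}
[D]*_0[E]=[l],\qquad[D]*_0[l]=[pt]-T[E],\qquad[D]*_0[pt]=0.
\end{equation}
So multiplication by $[D]$ has the eigenvalues $\pm\sqrt{-T}$.
\end{proof}

\subsection{Klein Bottles in $S^2\times S^2$}
Let $M=S^2(a)\times S^2(b)$ with $a<2b$. Use affine coordinates $z_j=e^{\xi_j+i\theta_j}$ on the factors, so that
\begin{equation}
p_1=\frac a2\tanh\xi_1,\qquad p_2=\frac b2\tanh\xi_2,\qquad\omega=\frac1{2\pi}\sum_jdp_j\wedge d\theta_j.
\end{equation}
Let $Q$ be the closure of $\{1+z_1^2z_2=0\}$, let $B=\{z_2=0\}+\{z_2=\infty\}$, and let
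\begin{equation}
D=\frac a2\,Q+\frac{2b-a}4\,B.
\end{equation}
This divisor is Poincar\'e dual to $\omega$. Up to a change of coordinates, its support is the one used in \cite{Ga} for $a=b$.

\begin{lem}\label{Kleinskeleton}
The skeleton of $D$ is $\mathcal K$.
\end{lem}
\begin{proof}
Let $\eta=2\xi_1+\xi_2$ and $\vartheta=2\theta_1+\theta_2$. Up to a constant,
\begin{equation}
2\pi\psi=\frac a4\log(\cosh\eta+\cos\vartheta)-\frac a2\log\cosh\xi_1-\frac b2\log\cosh\xi_2.
\end{equation}
Hence $Z\vartheta$ is a positive multiple of $\sin\vartheta$, and
\begin{equation}
Zp_1=p_1-2\Pi,\qquad Zp_2=p_2-\Pi,\qquad\text{where }\Pi=\frac a4\cdot\frac{\sinh\eta}{\cosh\eta+\cos\vartheta}.
\end{equation}
So $\mu=p_1-2p_2$ satisfies $Z\mu=\mu$ on $X$, which forces $L\subset\{\mu=0\}$. The set $\mathcal K$ is the closure of $\{\mu=\vartheta=0\}$. It is a compact invariant subset of $X$, so $\mathcal K\subset L$.

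At a point of $\{\mu=0\}\setminus\mathcal K$ we have $|p_2|<a/4$ and $\cos\vartheta<1$. On $\{\mu=0\}$ the numbers $\xi_1,\xi_2,\eta,p_2,\Pi$ have the same sign, and
\begin{equation}
|p_2|=\frac a4\tanh|\xi_1|\leq\frac a4\tanh\frac{|\eta|}2\leq|\Pi|.
\end{equation}
So $|p_2|$ and $\cos\vartheta$ are non-increasing along the flowline through the point. If the point were in $L$, this gradient flowline would accumulate at a zero of $Z$ with $|p_2|<a/4$ and $\cos\vartheta<1$. Such a zero has $\vartheta=\pi$. But then $|\Pi|=\frac a4\coth(|\eta|/2)>|p_2|$, so $Zp_2\neq0$, a contradiction.
\end{proof}

\begin{cor}[Proof of Theorem \ref{Klein}]
The Klein bottle $\mathcal K$ is superheavy if $a\leq b$, and is not heavy if $a>b$.
\end{cor}
\begin{proof}
Suppose $a\leq b$. Let $N_2=S^2(b)$, $\lambda_1=a/2$ and $\lambda_2=(b-a)/2$. Then $D+\lambda_1K_1+\lambda_2K_2$ is numerically trivial, and
\begin{equation}
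D=\lambda_1\left(Q+\tfrac12B\right)+\lambda_2B.
\end{equation}
The smooth curve $Q$ meets each component of $B$ in one simple tangency. Two blow-ups resolve it. Their exceptional curves have log discrepancies $2$ and $3$, and $Q+\frac12B$ has orders $\frac32$ and $3$ along them. So $(M,Q+\frac12B)$ is log canonical, that is, $v(Q+\frac12B)\leq A_1(v)$ for all $v$. Also $v(B)\leq A_2(v)$, because $B$ is pulled back from a reduced divisor on the curve $N_2$. Theorem \ref{main} applies with $F=M$ and $\sigma=0$, so $\mathcal K$ is superheavy by Lemma \ref{Kleinskeleton}.

Now suppose $a>b$, so $\hbar=b>a/2$. Proposition \ref{reverse} gives $c([Q],-\frac a2\rho)\leq-\frac a2$. The classes $x=T^{-b/2}[S^2\times pt]$ and $y=T^{-a/2}[pt\times S^2]$ satisfy $x^2=y^2=[M]$, and
\begin{equation}
[Q]=T^{b/2}x*\big([M]+2T^{(a-b)/2}x*y\big).
\end{equation}
The last factor is inverted by a geometric series. So $[Q]$ is invertible, and $\val([Q]^{-k})=-kb/2+O(1)$. By \eqref{triangle},
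\begin{equation}
c\left([M],-\tfrac{ka}2\rho\right)\leq-\frac{ka}2+\frac{kb}2+O(1).
\end{equation}
Thus $\zeta(-\rho)<0$. Since $\rho$ vanishes on $\mathcal K$, the Klein bottle is not heavy.
\end{proof}

\section{Appendix}

\subsection{Transversality for Jets}

\begin{lem}\label{transversality}
In Setting \ref{tower}, fix countably many smooth irreducible locally closed subvarieties $W$ of the spaces $J_mN_j$. There are arbitrarily $C^\infty$-small adapted perturbations $\nu$ with the following property. If $u:\CP^1\to M$ is a $\nu$-curve, and the $m$-jet of $\pi_j\circ u$ at $\infty$ lies in one of the subvarieties $W\subset J_mN_j$, then $\codim W\leq n_j-K_j\cdot[u]$.
\end{lem}
\begin{proof}
Consider smooth families of vector fields which are supported in $-1\leq s\leq0$ and project to every $N_j$. Let $\mathcal P$ be a separable Banach space of such families, continuously and densely embedded for the $C^\infty$ topology; for instance, use Floer's $C^\epsilon$ norm. Vector fields can be lifted along a submersion with a prescribed value at one point. So the projections to $N_j$ of projectable vector fields span every tangent space of $N_j$.

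The map $\pi_j\circ u$ solves the perturbed equation on $N=N_j$ for the projection of $\nu$. Fix a class $B\in H_2(N)$. Let $\mathcal U$ be the set of pairs $(\bar u,\nu)$, where $\nu\in\mathcal P$ and $\bar u:\CP^1\to N$ is a solution in class $B$. We claim that $\mathcal U$ is a smooth Banach manifold, and that taking the $m$-jet at $\infty$ is a submersion $\mathcal U\to J_mN$.

The linearisation in $\bar u$ is a real Cauchy--Riemann operator $\mathcal D$ on $E=\bar u^*TN$. Near $\infty$ it is the $\bar\partial$-operator of a holomorphic bundle. So for each $k\geq0$ it induces a real Cauchy--Riemann operator $W^{1,p}\to L^p$ on the twisted bundle $E(-k\infty)$, where $p>2$. On this bundle, the universal linearisation
\begin{equation}\label{universal}
(\xi,\nu')\mapsto\mathcal D\xi-\nu'(\bar u)
\end{equation}
has closed image. An element annihilating the image is a smooth solution of the adjoint equation. It vanishes on the annulus $-1<s<0$, because $\nu'$ can be concentrated near any point of the annulus and can point in any direction. By unique continuation it vanishes everywhere. So \eqref{universal} is surjective for every $k$.

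The case $k=0$ shows that $\mathcal U$ is a manifold, and the jet map is smooth by Cauchy's formula. Given a tangent vector to $J_mN$, represent it by a section $\xi_0$ of $E$ which is holomorphic near $\infty$. Then $\mathcal D\xi_0$ vanishes near $\infty$. By the case $k=m+1$, we can solve $\mathcal D\xi_1-\nu'(\bar u)=-\mathcal D\xi_0$ with $\xi_1$ holomorphic near $\infty$ and vanishing there to order $m+1$. The pair $(\xi_0+\xi_1,\nu')$ is tangent to $\mathcal U$ and has the required jet. This proves the claim.

The preimage of $W$ in $\mathcal U$ is therefore a submanifold. By Riemann--Roch, its projection to $\mathcal P$ is Fredholm of index $2(n_j-K_N\cdot B-\codim W)$. If this is negative, the image is meagre by the Sard--Smale theorem. There are countably many pairs $(W,B)$, so the result follows from Baire's theorem.
\end{proof}

When $r=1$, or when $(M,\omega)$ is a product and the $\pi_j$ are projections, the same proof works with perturbations $\nu=JX_{h_{s,t}}$, taking $h_{s,t}$ to be a sum of functions on the factors in the second case. So Theorems \ref{nef}--\ref{Klein} need Lemma \ref{PSS} only for Hamiltonian perturbations.

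\end{document}
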